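# Scaling function for stretched self-avoiding polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Richard, Jensen and Guttmann conjectured that the tricritical scaling function of rooted self-avoiding polygons is the logarithmic derivative of the Airy function. We prove this form for the class of all square lattice self-avoiding polygons under a stretching force of any positive strength. The expansion is uniform, has an explicit error term and extends beyond the poles of the scaling function. We deduce the predicted amplitude ratios for all area moments. The same ratios hold for uniformly chosen polygons whose width is any fixed fraction, between 0 and 1/2, of their perimeter. The conjecture at zero force is not settled here.

## 1 Introduction

Self-avoiding polygons (SAPs) counted by perimeter and area are the standard lattice model of planar vesicles. Richard, Jensen and Guttmann [1, 2] predicted their scaling function from an analysis of $q$-algebraic functional equations, and Cardy [3] reached the same prediction by field theory. It implies that the area of a long polygon has the Airy distribution. The evidence in [1] is numerical, and that paper also asks for a proof that a uniform asymptotic expansion exists.

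Such expansions are known for staircase polygons [4] and Dyck paths [5]. Airy limit laws are known for families defined by $q$-functional equations, see [6] and the review [7]. To our knowledge, all earlier proofs of Airy scaling for lattice polygons concern restricted classes with an exact recursion. For unrestricted honeycomb polygons, the size exponent $3/4$ was obtained recently [8], but this does not give the area law. For SAPs under a force, earlier work determines the free energy and the phase diagram [9, 10].

Here we allow every SAP on the square lattice and give it the weight $y^{\text{width}}$. For each $y>1$ we prove the predicted scaling function, the crossover exponent $2/3$ and all area moment ratios. No functional equation is used. The restriction $y>1$ is essential to our method: a stretched polygon is long and thin, unlike a typical polygon at $y=1$.

Our starting point is the Ornstein–Zernike theory of Chayes and Chayes [11]. Cutting two interacting paths at their common renewal points is an idea used for percolation and random-cluster models in [12, 13]. The Airy operator was derived for area-tilted walks and Ising interfaces in [14, 15]. What we add is an operator estimate that handles the mutual avoidance of the two sides of a polygon and holds for complex activities. This gives the uniform expansion and the asymptotics at fixed perimeter.

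The next section defines the model and states the results. We then express the generating function through a transfer operator and extract its scaling function. The two following sections treat area moments and polygons of prescribed width. We close with the remaining open problem.

## 2 Stretched polygons and their scaling behaviour

Let $p_{m,n,w}$ be the number of SAPs on $\mathbb Z^2$, up to translation, with perimeter $m$, area $n$ and horizontal extent $w$. Fix $y>1$, corresponding to a force $\log y$, and put
$$G(x,q)=\sum_{m,n,w}p_{m,n,w}\,x^mq^ny^w .$$

For rooted SAPs without force, [1] predicts a singular part $(1-q)^{1/3}F((x_c-x)(1-q)^{-2/3})$, where $F$ is a rescaling of $\mathrm{Ai}'/\mathrm{Ai}$. For the area at fixed perimeter, the prediction can be written as
$$\lim_{m\to\infty}\frac{\langle n^k\rangle_m}{k!\,\langle n\rangle_m^k}=\frac{(-1)^{k+1}c_k\,2^{1-k}\pi^{(1-k)/2}}{\Gamma((3k-1)/2)},\tag{2.1}$$
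where $c_0=1$ and $c_k+(3k-4)c_{k-1}+\frac12\sum_{i=1}^{k-1}c_ic_{k-i}=0$. For $k=2,3$ the values are $5/(3\pi)$ and $5/(8\pi)$.

Our constants come from a single walk. Write $X$ for the horizontal coordinate. A *bridge* of span $T$ is a self-avoiding walk $\omega$ from the origin which then stays in $1\le X\le T$ and ends at $X=T$. A level $k\in\{1,\dots,T-1\}$ is a *break* if $\omega$ crosses the line $X=k+\frac12$ exactly once. A bridge without breaks is *irreducible*.

Let $B_T(x)$ and $\Lambda_T(x)$ be the length generating functions of all bridges and of irreducible bridges of span $T$. Let $\mu$ be the connective constant. We use the following results for $0<x<1/\mu$, from [11] and [16, Chapter 4].

* The mass $M(x)=-\lim T^{-1}\log B_T(x)$ is finite and positive. It is concave and strictly decreasing in $\log x$, and tends to $0$ as $x\uparrow1/\mu$.
* One has $\sum_T\Lambda_T(x)e^{M(x)T}=1$, and the terms of this sum decay exponentially.

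Since $x^T\le B_T(x)\le\sum_{N\ge T}(4x)^N$, we have $M(x)=-\log x+O(1)$ as $x\to0$. Hence there is a unique $x_c<1/\mu$ with $2M(x_c)=\log y$. The weights $x_c^{|\omega|}y^{T/2}$ form a probability law on irreducible bridges. Under this law, set
$$v=\frac{\text{mean length}}{\text{mean span}}=-x_cM'(x_c),\qquad \Delta=\frac{\text{mean square vertical displacement}}{\text{mean span}} .$$
We use the variables
$$x=x_ce^{-t},\qquad q=e^{-\epsilon},\qquad \alpha=\frac{2v}{\Delta},\qquad \delta=\Big(\frac\epsilon\Delta\Big)^{1/3},\qquad s=\frac{\alpha t}{\delta^2}.$$
The zeros of the Airy function are $z_1=-2.338\ldots>z_2>\cdots$.

**Theorem 1.** *For $0<q<1$, the function $G$ continues meromorphically to a disc of radius larger than $x_c$ and independent of $q$. There is a constant $a>0$ such that, for small $|t|$ and small $\epsilon\ge0$,*
$$G(x,q)=G(x_c,1)+a\,\delta\,\frac{\mathrm{Ai}'(s)}{\mathrm{Ai}(s)}+O\big(|t|+\epsilon^{2/3}\big).\tag{2.2}$$
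*This holds uniformly in each of the following regions:*

1. *$|\arg t|\le3\pi/4$, where for $\epsilon=0$ the middle term is $-a\sqrt{\alpha t}$;*
2. *$\epsilon>0$ and $s$ in a fixed compact set that contains no zero of $\mathrm{Ai}$.*

*As $q\uparrow1$, each $z_j$ is a limit of poles of $G$ in the variable $s$, and the radius of convergence satisfies*
$$\log\frac{x_c(q)}{x_c}\sim\frac{|z_1|\Delta^{1/3}}{2v}\,(1-q)^{2/3}.\tag{2.3}$$

Let $\mathcal B$ be the area under a normalised Brownian excursion, and put $\gamma=\sqrt\Delta/(2v^{3/2})$. Perimeters are always even.

**Theorem 2.** *As $m\to\infty$,*
$$\sum_{n,w}p_{m,n,w}y^w=a\sqrt{\alpha/\pi}\;x_c^{-m}m^{-3/2}\big(1+O(m^{-1/2})\big).$$
*For polygons of perimeter $m$ weighted by $y^w$, the variable $n/m^{3/2}$ converges to $\gamma\mathcal B$ in distribution and with all moments. In particular (2.1) holds for every $k$.*

**Theorem 3.** *Let $0<\rho<1/2$. There is $y>1$ with $2v=1/\rho$. For this $y$ and $w=\lfloor\rho m\rfloor$, the number of SAPs of perimeter $m$ and width $w$ is asymptotic to a positive constant times $x_c^{-m}y^{-w}m^{-2}$. Under the uniform law on these polygons, $n/m^{3/2}$ converges to $\gamma\mathcal B$ in distribution and with all moments.*

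Below, $C$ and $c$ are positive constants that may depend on $y$ and may change from line to line.

## 3 Transfer operator

A *block* of width $T$ is an ordered pair $(\omega,\omega')$ of bridges of span $T$ with no common break. The two bridges may intersect. Give it the weight $x_c^\ell y^T$, where $\ell=|\omega|+|\omega'|$. This is the probability of obtaining the block from two independent sequences of irreducible bridges, stopped at their first common renewal level. We write $\mathbb P$ and $\mathbb E$ for these weights.

We first show that they have total mass one and that
$$\mathbb E\,e^{c\ell}<\infty.\tag{3.1}$$
The renewal theorem with exponential tails gives $B_T(x_c)y^{T/2}=b+O(e^{-cT})$ for some $b>0$. So $V(z)=\sum_{T\ge0}B_T(x_c)^2y^Tz^T$ is meromorphic beyond the unit circle and has a pole at $1$. The function $\mathbb Ez^T=1-1/V(z)$ is then meromorphic there, bounded in the unit disc and equal to $1$ at $z=1$. Hence $\mathbb P$ is a probability law and $T$ has an exponential tail.

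Next, $\mathbb P(\ell>N,\,T\le\eta N)\le y^{\eta N}(\mu x_c)^{N+o(N)}$, which is exponentially small for small $\eta$. This proves (3.1).

Let $\xi$ be the vertical displacement of $\omega$ minus that of $\omega'$. Its law is symmetric, and $|\xi|\le\ell$. The two displacements are uncorrelated, because either bridge may be reflected vertically. Wald's identities give
$$\tau:=\mathbb ET,\qquad\lambda:=\mathbb E\ell=2v\tau,\qquad D:=\tfrac12\mathbb E\xi^2=\Delta\tau.\tag{3.2}$$

For $r\ge1$, let $\Omega_r$ be the event that $\omega$, started at height $r$, avoids $\omega'$, started at height $0$. On $\Omega_r$ the final gap $r'=r+\xi$ is positive. Remove the first half-edge of each path and add a horizontal half-edge at its end. The paths then cross the slab $\frac12\le X\le T+\frac12$ and enclose an area $n_r$ in it. We have
$$\Omega_r^c\subset\{\ell\ge r\},\qquad\text{and on }\Omega_r:\quad |n_r-rT|\le\ell^2,\quad n_r\ge\tfrac12(r+r').\tag{3.3}$$
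The last bound comes from the two half-columns at the ends of the slab. Define
$$K(r,r')=\mathbb E\big[e^{-t\ell-\epsilon n_r};\ \Omega_r,\ r+\xi=r'\big],\qquad H=1-K.$$
Left–right reflection shows that $K(r,r')=K(r',r)$.

Now cut a polygon along every line $X=k+\frac12$ that it crosses exactly twice. Between consecutive cuts it consists of two disjoint paths. They run from left to right, since otherwise the polygon would be disconnected. They therefore form a block satisfying $\Omega_r$. The parts before the first cut and after the last cut are called *caps*. Conversely, any sequence of a cap, such blocks and a cap, with matching gaps, is a SAP.

Let $R(r)$ be the generating function of left caps with gap $r$, or equally of right caps. Let $G_0$ be that of polygons without a cut. With the bilinear pairing $\langle f,g\rangle=\sum_{r\ge1}f(r)g(r)$, we obtain for $\operatorname{Re}t>0$
$$G=G_0+\langle R,H^{-1}R\rangle.\tag{3.4}$$

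Caps and uncut polygons are controlled by blocks. In a left cap, delete the lowest vertical edge of the leftmost column and the two final half-edges. Then add an initial horizontal edge to each remaining path. This is an injection into blocks which preserves length and increases width by $\frac12$. For an uncut polygon, delete the lowest vertical edge in both extreme columns and add the two initial edges.

By (3.1), $G_0$ and $R$ are therefore analytic in $\operatorname{Re}t>-c$. If $R_0$ denotes $R$ at $t=\epsilon=0$, then
$$0<R_0(r)\le Ce^{-cr},\qquad |R(r)-R_0(r)|\le C(|t|+\epsilon)e^{-cr}.\tag{3.5}$$
Likewise $G_0$ differs from its value at $t=\epsilon=0$ by $O(|t|+\epsilon)$.

Formula (3.4) continues $G$ wherever $H$ is invertible on $\ell^2(\mathbb N)$. For $\epsilon>0$, (3.3) gives $|K(r,r')|\le Ce^{-\epsilon(r+r')/2}$, so $K$ is compact. The analytic Fredholm theorem gives the meromorphic continuation in Theorem 1.

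The next lemma excludes other singularities near the circle $|x|=x_c$. For later use we allow $y$ to be replaced by $ye^{i\beta}$.

**Lemma 1.** *For each $\eta>0$ there is $c>0$ with the following property. Suppose $|\operatorname{Re}t|\le c$ and $\epsilon\ge0$, and that $(\operatorname{Im}t,\beta)\in[-\frac\pi2,\frac\pi2]\times[-\pi,\pi]$ is at distance at least $\eta$ from the origin. Then $\|K\|\le1-c$.*

*Proof.* Consider the three blocks in which both bridges have steps E, or both EN, or both EENWNE. They have $\xi=0$ and $(T,\ell)=(1,2),(1,4),(2,12)$. At $\operatorname{Re}t=0$, each contributes to $K(r,r)$ its probability, times a factor in $[0,1]$, times the phase $e^{i(\beta T-\ell\operatorname{Im}t)}$.

The three phases agree only when $\operatorname{Im}t=\beta=0$. By compactness, $\sum_{r'}|K(r,r')|\le1-c$ uniformly in $r$ and $\epsilon$. By (3.1) this persists for small $\operatorname{Re}t$. Symmetry and the Schur test finish the proof. ∎

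## 4 Scaling function

We bound $H^{-1}$, solve the equation $Hu=R$ approximately, and insert the result into (3.4). Throughout, $\kappa=|t|^{1/2}+\epsilon^{1/3}$ is small and positive.

For sequences $f$ on $r\ge1$, set $f(0)=0$ and let $\|f\|$ be the $\ell^2$ norm. Put
$$\|\nabla f\|^2=\sum_{r\ge0}|f(r+1)-f(r)|^2,\qquad\|f\|_\kappa^2=\|\nabla f\|^2+\kappa^2\|f\|^2,$$
$$N(f)=\|\nabla f\|^2+\sum_r\min(\epsilon r,1)|f(r)|^2 .$$
Let $\|\cdot\|_*$ be the norm dual to $\|\cdot\|_\kappa$. We often use $|f(r)|\le\sqrt r\,\|\nabla f\|$. Splitting the sum at $r=\epsilon^{-1/3}$, this gives
$$\epsilon^{2/3}\|f\|^2\le N(f).\tag{4.1}$$

**Lemma 2.** *For $|\arg t|\le3\pi/4$,*
$$|\langle\bar f,Hf\rangle|\ge c\big(N(f)+|t|\,\|f\|^2\big)\ge c\|f\|_\kappa^2 .$$
*Hence $H$ is invertible and*
$$\|H^{-1}g\|_\kappa\le C\|g\|_* .\tag{4.2}$$

*Proof.* Put $k(r)=1-\sum_{r'}K(r,r')$. By symmetry,
$$\langle\bar f,Hf\rangle=\tfrac12\sum_{r,r'}K(r,r')|f(r)-f(r')|^2+\sum_rk(r)|f(r)|^2.\tag{4.3}$$
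Let $P(f)$ be this form at $t=0$. At $t=0$, blocks of width one give
$$K(r,r+1)\ge ce^{-\epsilon(r+1)},\qquad k(r)\ge\mathbb P(\Omega_r^c)+c(1-e^{-\epsilon r}),$$
and $\mathbb P(\Omega_1^c)>0$. Use the first sum in (4.3) for $r\le1/\epsilon$ and the second sum for $r>1/\epsilon$. This gives $P(f)\ge cN(f)$.

Cauchy–Schwarz gives $\sum_r|f(r+\xi)-f(r)|^2\le\xi^2\|\nabla f\|^2$. Expanding $e^{-t\ell}$ in (4.3), we obtain
$$\langle\bar f,Hf\rangle=P(f)+t\sum_rL(r)|f(r)|^2+O\big(|t|\,\|\nabla f\|^2+|t|^2\|f\|^2\big).\tag{4.4}$$
Here $L(r)=\mathbb E[\ell e^{-\epsilon n_r};\Omega_r]$ lies between $ce^{-\epsilon r}$ and $C$.

For $P,Q\ge0$ and $t$ in the sector, $|P+tQ|\ge c(P+|t|Q)$. Also $e^{-\epsilon r}+\min(\epsilon r,1)\ge1$. The error in (4.4) is absorbed for small $|t|$, which proves the first inequality. The second follows from (4.1). ∎

Let $K_0$, $H_0$ and $k_0$ denote the values at $t=\epsilon=0$, and let $\iota(r)=r$. Since $\mathbb E\xi=0$, both
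$$k_0=H_01=\mathbb P(\Omega_r^c),\qquad j:=H_0\iota=\mathbb E[r+\xi;\Omega_r^c]$$
decay exponentially in $r$.

**Lemma 3.** *If $S$ decays exponentially, there is a unique $u$ with $\|\nabla u\|<\infty$ and $H_0u=S$. It converges exponentially fast as $r\to\infty$. For $S=R_0$, call the solution $u_0$ and its limit $u_\infty$. Then*
$$\langle R_0,\iota\rangle-\langle u_0,j\rangle=Du_\infty>0.\tag{4.5}$$

*Proof.* At $t=\epsilon=0$, the form (4.3) is bounded above and below by multiples of $\|\nabla f\|^2$. The Lax–Milgram theorem gives existence and uniqueness.

Extend $u$ by zero to $\mathbb Z$. For $r\ge1$,
$$u(r)-\mathbb Eu(r+\xi)=S(r)-\mathbb E[u(r+\xi);\Omega_r^c].$$
By (3.1) and (3.3), the left side decays exponentially as $r\to\pm\infty$. Write $1-\mathbb Ez^\xi=(2-z-z^{-1})Q(z)$. The function $Q$ is analytic near the unit circle. It has no zero on the circle, because $Q(1)=D$ and $\mathbb P(\xi=1)>0$. Convolving with the Laurent coefficients of $1/Q$ shows that the second differences of $u$ decay exponentially. As $\nabla u\in\ell^2$, so do the first differences.

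By symmetry of $K_0$, summing $rR_0(r)-u_0(r)j(r)$ over $r\le I$ gives
$$\sum_{r\le I<r'}K_0(r,r')\big(r'u_0(r)-ru_0(r')\big).$$
As $I\to\infty$, this tends to $u_\infty\sum_{i\ge1}i^2\,\mathbb P(\xi=i)=Du_\infty$.

For positivity, let $u_1$ solve $H_0u_1=j$ and put $h=\iota-u_1$. Then $K_0h=h$ and $h(r)\to\infty$. The kernel $K_0$ is substochastic and $K_0(r,r+1)>0$. A negative minimum of $h$ at $r$ would therefore also be attained at $r+1,r+2,\dots$, which is impossible. So $h\ge0$. The left side of (4.5) equals $\langle R_0,h\rangle$, which is positive. ∎

Away from small gaps, $H$ acts like the Airy operator
$$\mathcal L\psi=-D\psi''+(\lambda t+\tau\epsilon r)\psi .$$
Write $E(r)=\kappa^2e^{-cr}+\kappa^3e^{-c\kappa r}$. This error term satisfies $\|E\|_*=O(\kappa^{3/2})$.

**Lemma 4.** *Suppose that*
$$|\psi^{(i)}(r)|\le C\kappa^ie^{-c\kappa r}\qquad(r\ge0,\ 0\le i\le3).\tag{4.6}$$
*Then $H\psi=\mathcal L\psi+\psi(0)k_0+\psi'(0)j+O(E)$.*

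*Proof.* The value of $H\psi-\psi(0)k_0-\psi'(0)j$ at $r$ is $\mathbb EZ$, where
$$Z=\begin{cases}\psi(r)-e^{-t\ell-\epsilon n_r}\psi(r+\xi)+\xi\psi'(0)&\text{on }\Omega_r,\\ \psi(r)-\psi(0)-r\psi'(0)&\text{on }\Omega_r^c.\end{cases}$$
Compare this with
$$Y=\xi\big(\psi'(0)-\psi'(r)\big)-\tfrac12\xi^2\psi''(r)+(t\ell+\epsilon rT)\psi(r),$$
whose mean is $\mathcal L\psi(r)$.

On $\Omega_r$, apply Taylor's formula with (3.3), $|t|\le\kappa^2$ and $\epsilon\le\kappa^3$. This gives
$$|Z-Y|\le C\kappa^3e^{-c\kappa r}\ell^4e^{C\kappa\ell}.$$
On $\Omega_r^c$ we have $r\le\ell$, and both $Z$ and $Y$ are $O(\kappa^2\ell^2)$. Take expectations and use (3.1). ∎

**Lemma 5.** *The operator $H$ is also invertible in region 2 of Theorem 1, and (4.2) holds there.*

*Proof.* Here $\kappa\asymp\delta$ and $K$ is compact. It suffices to prove $\|f\|_\kappa\le C\|Hf\|_*$.

Suppose instead that, along a sequence, $\epsilon\to0$, $s\to s_0$, $\|f\|_\kappa=1$ and $\|Hf\|_*\to0$. By (4.4),
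$$\operatorname{Re}\langle\bar f,Hf\rangle\ge cN(f)-C\delta^2\|f\|^2 .$$
Hence $N(f)\le C$ and $\delta\|f\|\ge c$.

Define $\Psi(\delta r)=\delta^{1/2}f(r)$ and interpolate linearly. These functions vanish at $0$ and are bounded in $H^1(0,\infty)$. Their $L^2$ norms are bounded below. The bound on $N(f)$ gives $\int_I^\infty|\Psi|^2\le C/I+C\delta^2$. A subsequence therefore converges in $L^2$, and locally uniformly, to some $\Psi_0\ne0$ with $\Psi_0(0)=0$.

For $\chi\in C_c^\infty(0,\infty)$, put $g(r)=\delta^{1/2}\chi(\delta r)$. Then $\|g\|_\kappa=O(\delta)$, so $\langle f,Hg\rangle=\langle Hf,g\rangle=o(\delta)$. Lemma 4 now gives
$$\int_0^\infty\Psi_0(\sigma)\big(-\chi''(\sigma)+(s_0+\sigma)\chi(\sigma)\big)\,d\sigma=0 .$$
Thus $\Psi_0$ is a nonzero multiple of $\mathrm{Ai}(s_0+\cdot)$. This forces $\mathrm{Ai}(s_0)=0$, a contradiction. ∎

We can now prove Theorem 1. By (3.2), the decaying solution of $\mathcal L\psi=0$ with $\psi(0)=1$ is
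$$\psi(r)=\frac{\mathrm{Ai}(s+\delta r)}{\mathrm{Ai}(s)},\qquad\text{or}\qquad\psi(r)=e^{-r\sqrt{\alpha t}}\quad\text{if }\epsilon=0 .$$
It satisfies (4.6) in both regions. For bounded $s$, and for $\epsilon=0$, this is immediate. For large $s$ with $|\arg s|\le4\pi/5$, use $\kappa\asymp\delta|s|^{1/2}$, the asymptotic formula $\mathrm{Ai}(z)\sim(2\sqrt\pi)^{-1}z^{-1/4}e^{-2z^{3/2}/3}$ with its derivatives, and
$$\operatorname{Re}\big((s+\sigma)^{3/2}-s^{3/2}\big)\ge c\,\sigma(|s|+\sigma)^{1/2}\qquad(\sigma\ge0).$$

Take the trial solution
$$U=u_\infty\psi+(u_0-u_\infty).$$
Its second term decays exponentially, so applying $H-H_0$ to that term gives $O(\kappa^2e^{-cr})$. By Lemma 4 and (3.5), the residual satisfies
$$J:=R-HU=-u_\infty\psi'(0)\,j+O(E),\qquad\|J\|_*=O(\kappa).\tag{4.7}$$
Since $H$ is symmetric,
$$\langle R,H^{-1}R\rangle=\langle R,U\rangle+\langle U,J\rangle+\langle J,H^{-1}J\rangle .$$
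The last term is $O(\kappa^2)$ by (4.2). We also have $U=O(e^{-c\kappa r})$ and $U(r)=u_0(r)+u_\infty\psi'(0)r+O(\kappa^2r^2)$. Hence
$$\langle R,U\rangle=\langle R_0,u_0\rangle+u_\infty\psi'(0)\langle R_0,\iota\rangle+O(\kappa^2),$$
$$\langle U,J\rangle=-u_\infty\psi'(0)\langle u_0,j\rangle+O(\kappa^2).$$
Together with (3.4) and (4.5), this yields
$$G=\text{const}+Du_\infty^2\,\psi'(0)+O(\kappa^2).$$
Letting $t\downarrow0$ at $\epsilon=0$ identifies the constant as $G(x_c,1)$. This is (2.2), with $a=Du_\infty^2$.

Finally, integrate $\delta^{-1}G$ in $s$ around a small circle centred at $z_j$. By (2.2) the result tends to $2\pi ia$, so the circle encloses a pole of $G$. For any $\eta>0$ and small $\epsilon$, there is no singularity at real $s\ge z_1+\eta$. Since $G$ has nonnegative coefficients, Pringsheim's theorem gives (2.3). ∎

## 5 Area moments

Put $Z_m(\epsilon)=\sum_{n,w}p_{m,n,w}e^{-\epsilon n}y^w$. As $G$ is even in $x$, it has period $i\pi$ in $t$, and
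$$x_c^mZ_m(\epsilon)=\frac1{\pi i}\int e^{mt}G\,dt,\tag{5.1}$$
where the integral runs upwards over one period in $\operatorname{Re}t>0$.

Fix a small $t_1>0$ for which Lemma 2 holds on $|t|\le t_1$. Take $c\le t_1/2$ from Lemma 1 with $\eta=t_1/2$. We deform the contour into three parts:

* an arc of $|t|=1/m$ passing to the right of the origin;
* two rays from the arc to the points with $|t|=t_1$ and $\operatorname{Re}t=-c$;
* two vertical segments from those points to $\operatorname{Im}t=\pm\pi/2$.

Lemmas 1 and 2 justify the deformation, uniformly in small $\epsilon\ge0$. The vertical segments contribute $O(e^{-cm})$.

Let $\epsilon=\zeta m^{-3/2}$ with $\zeta\ge0$ fixed, and insert (2.2). The constant term integrates to zero over a period. The error term contributes $O(m^{-2})$. In the main term we extend the rays to infinity, at a cost $O(e^{-cm})$.

For $\zeta=0$, Hankel's formula gives the first claim of Theorem 2. For $\zeta>0$, the residues at the Airy zeros give
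$$x_c^mZ_m(\epsilon)=\frac{2a\delta^3}{\alpha}\sum_je^{z_j\delta^2m/\alpha}+O(m^{-2}).$$
Since $\delta^3(m/\alpha)^{3/2}=\gamma\zeta/\sqrt2$, it follows that
$$\frac{Z_m(\zeta m^{-3/2})}{Z_m(0)}=\sqrt{2\pi}\,\gamma\zeta\sum_je^{2^{-1/3}z_j(\gamma\zeta)^{2/3}}+O(m^{-1/2}).$$
The main term is the Laplace transform of $\gamma\mathcal B$ at $\zeta$, by the formula of Darling and Louchard [17]. This proves convergence in distribution.

For convergence of moments, it suffices to show $\langle n^k\rangle_m=O(m^{3k/2})$ for every $k$. Let $G^{[k]}=\sum n^kp_{m,n,w}x^my^w$.

**Lemma 6.** *For $k\ge1$, the function $G^{[k]}$ continues analytically up to the above contour. It is $O(|t|^{(1-3k)/2})$ on the arc and rays, and bounded on the vertical segments.*

*Proof.* Here $\epsilon=0$ and $\kappa=|t|^{1/2}$. Let $K^{[i]}$ and $R^{[i]}$ denote $K$ and $R$ with the $i$th power of the area inserted. Expand $n^k$ over the pieces of the polygon. Up to a bounded analytic term from uncut polygons, $G^{[k]}$ is a finite linear combination of
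$$\big\langle R^{[i]},\,H^{-1}K^{[i_1]}H^{-1}\cdots K^{[i_p]}H^{-1}R^{[i']}\big\rangle,\tag{5.2}$$
where $i_1,\dots,i_p\ge1$ and $i+i'+i_1+\dots+i_p=k$. The terms with $p=0$ are bounded, by (4.2).

Let $W_\nu$ be multiplication by $e^{\nu r}$. Replacing $H$ by $W_\nu HW_\nu^{-1}$ multiplies $K(r,r')$ by $e^{\nu(r-r')}$. The term linear in $\nu$ is antisymmetric in $r$ and $r'$. The quadratic form therefore changes by
$$O\big(\nu\|f\|\,\|\nabla f\|+\nu^2\|f\|^2\big).$$
So Lemma 2 remains valid for $0\le\nu\le c'\kappa$, if $c'$ is small. For such $\nu$ we obtain
$$\|W_\nu H^{-1}W_\nu^{-1}\|\le C\kappa^{-2},\qquad\|W_\nu H^{-1}R^{[i]}\|\le C\kappa^{-1}.$$
For $i=0$ we can do better. From $H^{-1}R=U+H^{-1}J$ and (4.7),
$$\|W_\nu H^{-1}R\|\le C\kappa^{-1/2}.$$
Moreover $|K^{[i]}(r,r')|\le Cr^ie^{-c|r-r'|}$, by (3.1) and (3.3). For $0\le\nu'<\nu$ this gives
$$\|W_{\nu'}K^{[i]}W_\nu^{-1}\|\le C(\nu-\nu')^{-i}.$$

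Read (5.2) from the right. Start with $\nu=c'\kappa$, and lower $\nu$ by $c'\kappa/k$ at each factor $K^{[\cdot]}$. If $i=i'=0$, the resulting bound is
$$C\kappa^{-1}\kappa^{-k}\kappa^{-2(p-1)}\le C\kappa^{1-3k}.$$
Otherwise $p\le i_1+\dots+i_p\le k-1$, and the bound is $C\kappa^{3-3k}$.

In the region of Lemma 1, conjugation by $W_\nu$ changes $K$ by $O(\nu)$ in norm. The same argument with a small fixed $\nu$ shows that (5.2) is bounded there. All these estimates are locally uniform in $t$, which gives analyticity. ∎

The contour integral (5.1), applied to $G^{[k]}$, now gives $x_c^m[x^m]G^{[k]}=O(m^{(3k-3)/2})$. Dividing by $x_c^mZ_m(0)\asymp m^{-3/2}$ proves the moment bound. The moments of the excursion area are [17]
$$\mathbb E\mathcal B^k=\frac{(-1)^{k+1}\,2\sqrt\pi\,k!\,c_k}{32^{k/2}\,\Gamma((3k-1)/2)} .$$
They give (2.1), and Theorem 2 is proved. ∎

## 6 Polygons of prescribed width

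We first check that every $\rho\in(0,\frac12)$ occurs. The function $v=-xM'(x)$ is continuous, by the implicit function theorem applied to $\sum_T\Lambda_Te^{MT}=1$. It tends to $1$ as $x\to0$, by concavity and $M=-\log x+O(1)$.

Duminil-Copin and Hammond [18] proved that for every $\eta>0$ there is $c>0$ such that at most a fraction $e^{-cN}$ of $N$-step self-avoiding walks reach distance $\eta N$. Splitting $B_T$ at length $T/\eta$ gives
$$M(x)\ge\min\big\{c,\ \eta^{-1}\log(1/\mu x)\big\}.$$
Since $M(x)\to0$ as $x\uparrow1/\mu$ and $\eta$ is arbitrary, $v$ is unbounded. We may thus choose $y$ with $\rho=1/(2v)=\tau/\lambda$.

To fix the width, replace $y$ by $ye^{i\beta}$ and write $Z_m(\beta,\epsilon)$ for the resulting coefficient. For small real $\beta$, the equation $\mathbb Ee^{-t_\beta\ell+i\beta T}=1$ has an analytic solution
$$t_\beta=i\rho\beta-\tfrac12\sigma_0^2\beta^2+O(\beta^3),\qquad\sigma_0^2=\operatorname{Var}(T-\rho\ell)/\lambda>0.\tag{6.1}$$
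Put $x=x_ce^{-t_\beta-t}$. The transfer operator keeps its form, with $\mathbb P$ replaced by the complex measure $\mathbb P_\beta=e^{-t_\beta\ell+i\beta T}\,\mathbb P$.

This measure has total mass one and uniformly bounded exponential moments. It is invariant under exchange of the two bridges and under left–right reflection. These properties give Lemma 4 and the identity in (4.5). We check the remaining inputs of Sections 4 and 5, for region 1 and $|\beta|\le\beta_0$ with $\beta_0$ small.

* **Lemma 2.** The first sum in (4.3) changes by $O(|\beta|\,\|\nabla f\|^2)$. Both measures have mass one, so $k(r)$ changes by
$$\mathbb E\big[(e^{-t_\beta\ell+i\beta T}-1)(1-1_{\Omega_r}e^{-t\ell-\epsilon n_r})\big]=O\big(|\beta|\,(e^{-cr}+|t|+\min(\epsilon r,1))\big).$$
The form therefore changes by $O(|\beta|)\,(N(f)+|t|\,\|f\|^2)$, and the lower bound persists. This includes the case $t=\epsilon=0$ used in Lemma 3.
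* **Lemma 3.** The function $Q$ remains nonzero near the unit circle. So $u_0$ depends continuously on $\beta$ and converges at a uniform exponential rate. Hence $u_\infty$ is continuous in $\beta$.
* **The bound (4.6).** The numbers $D,\lambda,\tau$ are continuous in $\beta$. So $\delta=(\tau\epsilon/D)^{1/3}$ and $s=\lambda t/(D\delta^2)$ are rotated by small angles. We still have $|\arg s|\le4\pi/5$, and the same Airy asymptotics apply.

Translate the contour of Section 5 by $t_\beta$. Lemma 1 still controls its vertical parts, after decreasing $c$ and $\beta_0$ if necessary. We obtain, uniformly in $|\beta|\le\beta_0$,
$$x_c^mZ_m(\beta,\zeta m^{-3/2})=e^{mt_\beta}m^{-3/2}\big(\Phi(\beta,\zeta)+O(m^{-1/2})\big)+O(e^{-cm}).$$
The Hankel integral $\Phi$ is continuous in $\beta$, and
$$\Phi(0,\zeta)=a\sqrt{\alpha/\pi}\;\mathbb Ee^{-\zeta\gamma\mathcal B}.$$
For $\beta_0\le|\beta|\le\pi$, Lemma 1 applies along a whole period, so $x_c^mZ_m(\beta,\epsilon)=O(e^{-cm})$.

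Now take $w=\lfloor\rho m\rfloor$. Fourier inversion in $\beta$ and Laplace's method with (6.1) give
$$x_c^my^w\sum_np_{m,n,w}\,e^{-\zeta n/m^{3/2}}\sim\frac{a\sqrt{\alpha}}{\sqrt2\,\pi\sigma_0}\,m^{-2}\;\mathbb Ee^{-\zeta\gamma\mathcal B}.$$
This proves the counting formula and convergence in distribution.

The proof of Lemma 6 uses the same inputs. It bounds $x_c^m[x^m]G^{[k]}$ by $C|e^{mt_\beta}|m^{(3k-3)/2}+Ce^{-cm}$ for $|\beta|\le\beta_0$, and by $Ce^{-cm}$ otherwise. Integrating over $\beta$ and dividing by the count gives $\langle n^k\rangle=O(m^{3k/2})$. This completes the proof of Theorem 3. ∎

## 7 Conclusion

The scaling function and amplitude ratios predicted in [1] hold for the full class of square lattice SAPs at every positive stretching force. The ratios also hold for uniform SAPs at every ratio of width to perimeter in $(0,\frac12)$. The scale of the area and the shape of the critical curve are fixed by the two single-walk quantities $v$ and $\Delta$. In the leading singular term, the avoidance between the two sides of the polygon enters only through the amplitude $a$.

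The case $y=1$ remains open. As $y\downarrow1$, the mass $M(x_c)$ vanishes and $v$ diverges, and our estimates are not uniform in this limit. A proof at zero force along these lines would need a replacement for the exponential bound (3.1).
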